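\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title[Density of states for the doubling map]{Absolute Continuity of the Density of States for Jacobi Operators Driven by the Doubling Map}
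\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one-dimensional Schr\"odinger and divergence-gradient operators whose coefficients are sampled along an orbit of the doubling map. For every $C^2$ sampling function, we prove that the integrated density of states is absolutely continuous on the whole real line. There is no restriction on the coupling constant, the energy, or the critical points of the sampling function. For step sampling functions the conclusion is known to fail at large coupling. The proof has two regimes, separated by the value $\frac12\log2$ of the Lyapunov exponent. Above this value, eigenvalues move almost linearly with the phase, and we show that their velocity is rarely small. At or below it, the direction of the solution decaying at $-\infty$ has a conditional law of dimension one, and a sum-product estimate turns this into absolute continuity.
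\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

Let $b,w$ be real continuous functions on $\T=\R/\Z$ with $w>0$. We study the operators
\begin{equation}\label{eq:J}
(J\psi)_i=\frac{b(x_i)\psi_i-\psi_{i-1}-\psi_{i+1}}{w(x_i)},\qquad x_i=2^ix \bmod 1,\quad i\ge0,\quad \psi_{-1}=0,
\end{equation}
where the phase $x$ is uniformly distributed. They are self-adjoint for the weights $w(x_i)$, and conjugation by $w^{1/2}$ makes them ergodic Jacobi matrices. We write $L(E)$ for the Lyapunov exponent and $\cN(E)$ for the integrated density of states (IDS), the limiting proportion of Dirichlet eigenvalues below $E$.

Two models are contained in \eqref{eq:J}. The choice $w=1$, $b=\lambda f$ gives the Schr\"odinger operator with potential $\lambda f(2^ix)$. The choice $b=2$, $w=1/a$ gives an operator with the same IDS as the divergence-gradient (div-grad) operator
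\begin{equation}\label{eq:divgrad}
(Hu)_i=a(x_i)(u_i-u_{i-1})-a(x_{i+1})(u_{i+1}-u_i).
\end{equation}
Indeed, in finite volume and up to boundary terms, $H=\nabla^*a\nabla$ and $J=a\nabla\nabla^*$.

The spectral theory of these models began at weak coupling. Chulaevsky--Spencer \cite{CS} found the asymptotics of $L$ for small $\lambda$. Bourgain--Schlag \cite{BS} proved localization and H\"older continuity of the IDS in that regime. Avila--Damanik--Zhang \cite{ADZ1,ADZ2} showed that $L>0$ off a discrete set for nonconstant H\"older potentials, and proved localization for small or locally constant ones. Monotone potentials at large coupling are treated by Peng--Wang--Piao \cite{PWP}. For \eqref{eq:divgrad}, Li--Wang--Zhang \cite{LWZ} obtained localization and local H\"older continuity of the IDS at small energies, under a nondegeneracy condition. They ask about the true regularity of the IDS and about energies away from the bottom of the spectrum. Their paper is our starting point.

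H\"older continuity does not decide whether the measure $d\cN$ has a density. For independent coefficients with bounded densities this follows from Wegner's estimate. Here a single number $x$ determines all the coefficients, each site contributes only one random binary digit, and the dependence on $x$ is not monotone. For some quasi-periodic operators absolute continuity is known through the work of Avila--Damanik \cite{AD} and Goldstein--Schlag \cite{GS}, by methods specific to rotations. Our main result settles the question for the doubling map.

\begin{theorem}\label{thm:main}
Let $b,w\in C^2(\T)$ with $w>0$. Then $\cN$ is absolutely continuous on $\R$.
\end{theorem}

\begin{corollary}
The IDS of \eqref{eq:divgrad} is absolutely continuous for every positive $a\in C^2(\T)$. The IDS of the Schr\"odinger operator with potential $\lambda f(2^ix)$ is absolutely continuous for every $f\in C^2(\T)$ and every $\lambda\in\R$.
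\end{corollary}

\begin{remark}
The theorem is not a consequence of mixing alone. The function $f=\mathbf 1_{[1/2,1)}$ gives the Anderson--Bernoulli model, for which $d\cN$ is singular at large $\lambda$ \cite{CKM,MM}. For $f(x)=\cos2\pi x$, the model of \cite{BS}, no such transition occurs. The continuity of the coefficients across the ends of the dyadic intervals enters decisively in Lemma~\ref{lem:rigid}.
\end{remark}

\begin{remark}
We obtain no bound on the density. In particular, we do not determine the optimal H\"older exponent asked for in \cite{LWZ}. We also do not treat sampling functions that are only $C^1$.
\end{remark}

To describe the proof, extend the orbit to $i<0$ by choosing preimages at random. Take an eigenvalue whose eigenfunction lives near the origin, and resample the digits of $x$ after the $n$th. The coefficients near the origin move by $2^{-n}$. Those near site $n$ change completely, but they carry weight $e^{-2Ln}$. If $2L>\log2$, the first effect dominates, and the eigenvalue is nearly linear in $x$. We then have to bound its velocity from below. If $2L\le\log2$, the eigenvalue is a rough function of $x$, and we use the following result.

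\begin{theorem}\label{thm:dim}
Let $b,w$ be as in Theorem~\ref{thm:main}. The following holds for $d\cN$-a.e.\ $E$ with $0<2L(E)\le\log2$. Given any value of $x_0$, the direction of $(\psi_{-1},\psi_0)$, where $\psi$ is the solution decaying at $-\infty$, has a law of exact dimension one.
\end{theorem}

Several ideas come from fractal geometry and random matrix products. The proof of Theorem~\ref{thm:dim} follows the scheme ``exponential separation and entropy growth'' of Hochman \cite{Ho} and Hochman--Solomyak \cite{HS}. Deriving separation from the absence of a smooth invariant structure is in the spirit of Tsujii \cite{Ts} and Ren--Shen \cite{RS}. We use Bourgain's sum-product theorem in the manner of Bourgain--Dyatlov \cite{BD} and J.~Li \cite{Li}. The principle that full dimension and Fourier decay together give absolute continuity is due to Shmerkin \cite{Sh}. Related results on convolutions of self-conformal measures were recently obtained by Algom--Rodriguez Hertz--Wang \cite{ARW}.

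The paper is arranged as follows.
\begin{itemize}
\item Section~\ref{sec:walk} removes a set of exceptional energies and proves large-deviation estimates at all the others.
\item Section~\ref{sec:nc} contains two non-concentration estimates.
\item Section~\ref{sec:dim} proves Theorem~\ref{thm:dim} and a smoothing estimate at fixed energy.
\item Section~\ref{sec:box} reduces Theorem~\ref{thm:main} to a statement about resampled eigenvalues.
\item Section~\ref{sec:proof} proves that statement in the two regimes.
\item The appendix proves a concentration inequality.
\end{itemize}

The constants $C,c>0$ may change from line to line. An event depending on a large parameter $n$ holds \emph{with high probability} (w.h.p.) if it fails with probability at most $Ce^{-cn}$. These constants may depend on tolerances fixed beforehand. We write $p\wedge q=\det(p,q)$, and $p^\perp$ is the rotation of $p$ by $\pi/2$. Points of $\RP$ are represented by unit vectors, with distance $|\xi\wedge\xi'|$.

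\section{Elementary Energies and Large Deviations}\label{sec:walk}

The energy is fixed in Sections~\ref{sec:walk}--\ref{sec:dim}, and $L=L(E)$. Put
\[
v=v_E=b-Ew,\qquad g(x)=\begin{pmatrix}v(x)&-1\\1&0\end{pmatrix},\qquad \vec\psi_i=\begin{pmatrix}\psi_{i-1}\\ \psi_i\end{pmatrix}.
\]
The equation $J\psi=E\psi$ reads $\vec\psi_i=g(x_i)\vec\psi_{i+1}$. Solving it from right to left gives a Markov chain. Let $\omega=(\omega_1,\omega_2,\dots)$ be independent fair binary digits, let $S$ be the shift, and let $\cF_k=\sigma(\omega_1,\dots,\omega_k)$. For $z=(y,\xi)\in[0,1]\times\RP$ set
\[
y_0=y,\qquad y_k=\frac{y_{k-1}+\omega_k}2,\qquad G_n(y)=G_n(y,\omega)=g(y_n)\cdots g(y_1),
\]
\[
\sigma_n(z)=\log|G_n(y)\xi|,\qquad z_n=(y_n,\xi_n),\qquad \xi_n=e^{-\sigma_n(z)}G_n(y)\xi .
\]

The following lemma is proved in the appendix.

\begin{lemma}\label{lem:conc}
Let $(\cF_k)$ be any filtration, and let $F_k$ be uniformly bounded random variables with
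\[
\E\big[\,|F_k-\E[F_k\mid\cF_{k+j}]|\ \big|\ \cF_k\big]\le C_0e^{-c_0j}\qquad(k,j\ge0).
\]
Then for every $\eps>0$, w.h.p.\ $\big|\sum_{k<n}(F_k-\E[F_k\mid\cF_k])\big|\le\eps n$. The constants depend only on $\eps$ and the assumed bounds.
\end{lemma}

The hypothesis holds whenever $F_k$ is within $Ce^{-cj}$ of an $\cF_{k+j}$-measurable variable, outside an event of conditional probability $Ce^{-cj}$ given $\cF_k$.

\begin{lemma}\label{lem:upper}
Let $\Lambda_n=\sup_y\|G_n(y)\|$. Then $\frac1n\E\log\Lambda_n\to L$. For every $\eps>0$ there is $\eps'>0$ such that w.h.p.
\[
\|G_{l-k}(y,S^k\omega)\|\le e^{L(l-k)+\eps n}\qquad\text{for all }y\in[0,1],\ 0\le k\le l\le n,
\]
and these bounds persist when each factor is changed by at most $\eps'$.
\end{lemma}

\begin{proof}
We have $\log\|G_{rN}(y)\|\le\sum_{i<r}\log\|G_N(y_{iN},S^{iN}\omega)\|$. The right side changes by $O_N(1)$ as $y$ varies. Averaging over $y$ and letting $r\to\infty$, then $N\to\infty$, proves the first claim. Now fix $N$ with $\E\log\Lambda_N<(L+\eps/2)N$. For small $\eps'$ this remains true if the supremum in $\Lambda_N$ includes the perturbed products. Cut $[k,l]$ into blocks of length $N$ and apply Hoeffding's inequality.
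\end{proof}

\subsection{Elementary energies}
Call $E$ \emph{elementary} if there are a continuous map $B:[0,1]\to SL_2(\R)$ and a probability measure $\nu$ on $\RP$ such that
\begin{equation}\label{eq:elem}
B(y_1)^{-1}g(y_1)B(y)\ \text{ preserves }\nu\qquad\text{for all }y\in[0,1],\ \omega_1\in\{0,1\}.
\end{equation}
For example, this holds if there is a continuous invariant line field, $g(y_1)\xi(y)=\xi(y_1)$. We use the continuity of $\cN$, the Thouless formula and oscillation theory; see \cite{Te}.

\begin{proposition}\label{prop:elem}
The elementary energies form a null set for the singular part of $d\cN$. Those with $L>0$ form a null set for $d\cN$.
\end{proposition}

\begin{proof}
Suppose first that the stabilizer of $\nu$ is compact. Then the transfer matrices at $E$ are uniformly bounded. Hence $L(E)=0$ and $L(E+i\eta)\le C\eta$, and the Thouless formula gives $\cN(E+\eta)-\cN(E-\eta)\le C\eta$. The points of finite upper density carry no singular mass.

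If the stabilizer is not compact, $\nu$ is supported on $r\le2$ points. Lift $B(y)\operatorname{supp}\nu$ to an increasing sequence of continuous angles $\theta_k(y)$, $k\in\Z$, with $\theta_{k+r}=\theta_k+\pi$. A continuous lift of $g(y_1)$ maps $\theta_k(y)$ to $\theta_{k+k(\omega_1)}(y_1)$ for some integers $k(0),k(1)$. So the mean rotation per step is $\pi(k(0)+k(1))/2r$. By oscillation theory it equals $\pm\pi\cN(E)$ modulo $\pi$. Thus $4\cN(E)\in\Z$. These energies form a $d\cN$-null set because $\cN$ is continuous.
\end{proof}

\emph{From here to the end of Section~\ref{sec:dim}, $E$ is not elementary.}

\begin{lemma}
$L>0$.
\end{lemma}

\begin{proof}
We use Ledrappier's invariance principle \cite{Le86} in the following form. Over a two-sided Bernoulli shift, take a log-integrable $SL_2(\R)$ cocycle with zero exponent which depends only on the forward coordinates. Then every invariant measurable family of probability measures on $\RP$ depends only on the forward coordinates.

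Suppose $L=0$, and put $\Pi_n(y,\omega)=G_n(0)^{-1}G_n(y)$. Then
\[
\Pi_{n+1}=\big(I+O(2^{-n}\|G_n(0)\|^2)\big)\Pi_n .
\]
By Lemma~\ref{lem:upper}, $\Pi_n$ converges a.s., uniformly in $y$, to a limit $\Pi$ with $\log\sup_y\|\Pi\|$ integrable. The map $(y,\omega)\mapsto(y_1,S\omega)$ is a two-sided Bernoulli shift with forward coordinates $\omega$. The conjugated cocycle
\[
\Pi(y_1,S\omega)\,g(y_1)\,\Pi(y,\omega)^{-1}=\lim_{n}G_n(0,S\omega)^{-1}G_{n+1}(0,\omega)
\]
depends only on $\omega$. Take a stationary measure of the chain $z_n$. It has the form $\int\delta_y\otimes\nu_y\,dy$, and $g(y_1)\nu_y=\nu_{y_1}$ a.e.\ because $y_1$ determines $y$. By the invariance principle, $\Pi(y,\omega)\nu_y$ does not depend on $y$. So \eqref{eq:elem} holds with $B=\Pi(\cdot,\omega)^{-1}$ for a typical $\omega$, first a.e.\ and then everywhere by continuity. This is a contradiction.
\end{proof}

\subsection{The rank-one limit}
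The next lemma is a version of Ruelle's perturbation theorem \cite{Ru}. Put $\widehat G_n=G_n/\|G_n\|_{C^1}$, where $\|F\|_{C^1}=\sup|F|+\sup|F'|$ on $[0,1]$.

\begin{lemma}\label{lem:rank}
There are $\eps,c>0$ with the following property. Suppose that for all $n\ge n_0$ the bounds of Lemma~\ref{lem:upper} hold and $\Lambda_n\ge e^{(L-\eps)n}$. Then there are unit vectors $\alpha_n$ and a function $\ell=\ell(\cdot,\omega):[0,1]\to\R^2$ with $\|\ell\|_{C^1}=1$ such that
\begin{equation}\label{eq:rank}
\|\widehat G_n-\alpha_n\ell^T\|_{C^1}\le Ce^{-cn}\qquad(n\ge n_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $k=\lfloor n/2\rfloor$ and write $G_n(y)=G_{n-k}(y_k,S^k\omega)G_k(y)$. The product rule gives $\|G_k\|_{C^1}\le Ce^{Lk+2\eps n}$. As a function of $y$, the first factor is within $C2^{-k}e^{L(n-k)+2\eps n}$ of a constant matrix in $C^1$. A matrix in $SL_2(\R)$ is within distance $1$ of a matrix of rank one. For small $\eps$ we get $\widehat G_n=\alpha_n\ell_n^T+O(e^{-cn})$ in $C^1$, with $\alpha_n$ constant.

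Next, $\widehat G_{n+1}$ is a bounded scalar multiple of $g(y_{n+1})\widehat G_n$, and $g(y_{n+1})$ is constant up to $O(2^{-n})$ in $C^1$. Hence $\ell_{n+1}=\pm\ell_n+O(e^{-cn})$. Adjust the signs and let $\ell=\lim\ell_n$.
\end{proof}

The hypothesis holds a.s.\ for some $n_0$. So $\ell$ is defined a.s., up to sign. From $G_{n+1}(y,\omega)=G_n(y_1,S\omega)g(y_1)$ we obtain
\begin{equation}\label{eq:equiv}
\ell(y,\omega)=\varkappa(\omega)\,g(y_1)^T\ell(y_1,S\omega),\qquad|\varkappa(\omega)|\ge c .
\end{equation}
We shall repeatedly use the following observation.

\smallskip\noindent(R) \emph{Let $\cR(y)$, $y\in[0,1]$, be subspaces of a finite-dimensional space, with closed graph. Suppose $\dim\cR(y_1)\ge\dim\cR(y)$ for both values of $\omega_1$. Then $\cR$ has constant dimension and is continuous.}

\smallskip\noindent Indeed, the set where the dimension is maximal is closed and invariant under both branches, so it is $[0,1]$.

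\begin{proposition}\label{prop:ldt}
The following hold uniformly in $z=(y,\xi)$ and $z'=(y',\xi')$.
\begin{enumerate}
\item[(a)] For every $\eps>0$ there is a neighborhood $U$ of $E$ such that, uniformly for $E'\in U$, the cocycle at $E'$ satisfies $\max_{k\le n}|\sigma_k(z)-L(E)k|\le\eps n$ w.h.p. In particular, $|L(E')-L(E)|\le\eps$.
\item[(b)] The bound \eqref{eq:rank} holds w.h.p.
\item[(c)] $\P(|\ell(y)\cdot\xi|\le r)\le Cr^c$.
\item[(d)] W.h.p., $\dist(z_n,z_n')\le e^{-cn}$ and $\sigma_n(z)-\sigma_n(z')=\log\frac{|\ell(y)\cdot\xi|}{|\ell(y')\cdot\xi'|}+O(e^{-cn})$.
\item[(e)] The direction $u^-(y,\omega)=\ell(y)^\perp/|\ell(y)|$ satisfies $|G_n(y)u^-|\le1$ w.h.p.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:equiv}, (R) applies to $\cR(y)=\{p:\ell(y)\cdot p=0\text{ a.s.}\}$. Dimension two is impossible since $\ell\ne0$. Dimension one would give a continuous invariant line field. So $\cR=0$. By \eqref{eq:rank}, for every $z$ we have $\sigma_n(z)/n\to L$ with positive probability. Therefore every ergodic stationary measure has exponent $L$.

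Limits of Ces\`aro averages of the chain are stationary. It follows, as in \cite{FK}, that $\E\sigma_N(z)/N\to L$ uniformly in $z$. For fixed $N$ this expectation is continuous in the energy, uniformly in $z$. Azuma's inequality on blocks of length $N$ gives (a). Lemmas~\ref{lem:upper} and~\ref{lem:rank} then give (b).

For any $\eps>0$ we have $|\widehat G_n(y)\xi|\ge e^{-\eps n}$ w.h.p. Together with (b) this gives (c), and (b) and (c) give (d). Finally,
\[
e^{\sigma_n(z)}\,|G_n(y)u^-|\,|\xi_n\wedge u^-(y_n,S^n\omega)|=|\xi\wedge u^-|\le1,
\]
so (e) follows from (a) and (c).
\end{proof}

Let $u^+(y)$ be the direction of the solution decaying at $+\infty$. It is defined for a.e.\ $y$, and $u^+(y_1)=g(y_1)u^+(y)$ in $\RP$. By (d), the law $\varpi$ of $(y,u^+(y))$ is the only stationary measure, and the law of $z_n$ converges weakly to it, uniformly in $z$. Also by (d), $u^+(y)$ is within $e^{-cj}$ of a function of the first $j$ digits of $y$, outside a set of measure $Ce^{-cj}$.

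\section{Non-concentration Estimates}\label{sec:nc}

\subsection{Relations between two phases}
For $y,y'\in[0,1]$ let $\nabla\ell=(\ell(y')-\ell(y))/(y'-y)$, read as $\ell'(y)$ if $y'=y$. We consider two kinds of random variables:
\begin{equation}\label{eq:types}
\mathrm{(I)}\quad p\cdot\ell(y)+q\cdot\nabla\ell,\qquad\qquad\mathrm{(II)}\quad\ell(y)^TQ\,\ell(y')+s\,\ell(y)\wedge\nabla\ell .
\end{equation}
Here $p,q\in\R^2$, $s\in\R$, and $Q$ is symmetric. We call $(p,q)$ and $(Q,s)$ the coefficients. For $y\ne y'$, (II) is a general bilinear form in $\ell(y)$ and $\ell(y')$.

By \eqref{eq:equiv}, such a variable equals $\varkappa$ or $\varkappa^2$ times a variable of the same kind at $(y_1,y_1',S\omega)$. The coefficients are transformed by a linear map. This map and its inverse are uniformly bounded, because $\|g(y_1')-g(y_1)\|\le C|y'-y|$.

\begin{lemma}\label{lem:rigid}
Let $y'=y$. If a variable \eqref{eq:types} vanishes almost surely, its coefficients are zero.
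\end{lemma}

\begin{proof}
In either case, let $\cR(y)$ be the space of coefficients giving a.s.\ zero. Observation (R) applies. By Proposition~\ref{prop:ldt}(c), $\ell(y)\ne0$ a.s.\ and its direction has no atoms.

Consider (II). A nonzero relation must have $s\ne0$. So if $\cR\ne0$, there is a continuous traceless matrix function $\Gamma$ with $\ell\wedge(\ell'+\Gamma^T\ell)=0$ a.s.\ on $[0,1]$. Solve $B'=\Gamma B$ with $B(0)=I$. Then $\tilde\ell=B^T\ell$ satisfies $\tilde\ell\wedge\tilde\ell'=0$, and
\[
\tilde\ell(y,\omega)=\varkappa\,A_{\omega_1}(y)^T\tilde\ell(y_1,S\omega),\qquad A_{\omega_1}(y)=B(y_1)^{-1}g(y_1)B(y).
\]
Differentiating, we find that $\tilde\ell(y_1,S\omega)$ is a.s.\ an eigenvector of the traceless matrix $(A_{\omega_1}'A_{\omega_1}^{-1})^T$. Its direction has no atoms, so this matrix is zero. Thus $A_0$ and $A_1$ are constant.

We now use the continuity of $g$ on $\T$. Put $\Pi=B(1)$. Evaluating both $A_0$ and $A_1$ at $y_1=\frac12$ gives $A_0=A_1\Pi$. Also $A_0=g(0)$ and $A_1=\Pi^{-1}g(1)\Pi$, with $g(0)=g(1)$. Hence
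\[
A_0^{-1}\Pi A_0=\Pi^2 .
\]
So $A_0$ and $A_1$ generate a quotient of the solvable group $BS(1,2)$. This group is amenable and preserves a probability measure on $\RP$. Then $E$ is elementary, a contradiction.

Consider (I). The map $(p,q)\mapsto q$ is injective on $\cR(y)$, and one step sends $q$ to $\frac12g(y_1)q$. If $\dim\cR=1$, we get a continuous invariant line field. If $\dim\cR=2$, then $\ell'(y)$ is a linear function of $\ell(y)$, which gives a relation of kind (II). Both are impossible.
\end{proof}

\begin{proposition}\label{prop:jets}
There is $\alpha\in(0,1)$ such that, for all $y,y'$, every variable $F$ in \eqref{eq:types} with coefficients of norm one satisfies $\P(|F|\le r)\le Cr^\alpha$.
\end{proposition}

\begin{proof}
Transport $F$ through $k$ steps and normalize its coefficients. Let $F_k$ be the absolute value of the resulting variable at $(y_k,y_k',S^k\omega)$. Then $|F|\ge C^{-k}F_k$. The expected absolute value of a variable \eqref{eq:types} is continuous in $y$, $y'$ and the coefficients. Since $|y_k-y_k'|\le2^{-k}$, Lemma~\ref{lem:rigid} and compactness give $\E[F_k\mid\cF_k]\ge c$ for $k\ge k_0$. Lemma~\ref{lem:conc} applies by Proposition~\ref{prop:ldt}(b). So w.h.p.\ some $k\le n$ has $F_k\ge c/2$, and then $|F|\ge\frac c2C^{-n}$.
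\end{proof}

\subsection{The direction $u^+$ avoids smooth curves}
The next proof uses a rescaling argument in the spirit of Yomdin \cite{Yo}.

\begin{proposition}\label{prop:curve}
Suppose $2L\le\log2$. There is $\gamma>0$ such that the following holds for large $n$. If $p:[0,1]\to\R^2$ satisfies $\|p\|_{C^2}\le e^{\gamma n}$ and $\inf|p|\ge e^{-\gamma n}$, then
\[
\Leb\{y:|p(y)\wedge u^+(y)|\le e^{-n}\}\le e^{-\gamma n}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:upper}, fix $N$ with $\E\log(2\cdot4^{-N}\Lambda_N^2)\le-2$. Read the digits of the uniform variable $y$ in blocks of length $N$, and use the filtration of these blocks. Put $p_0=p$ and
\[
p_{k+1}(t)=G_N(t,W)^{-1}p_k(t_N).
\]
Here $W$ is the $(k+1)$st block in reverse order, so the digits of $t_N$ are that block followed by the digits of $t$. With $\Lambda=\Lambda_N(W)$,
\[
\inf|p_{k+1}|\ge\Lambda^{-1}\inf|p_k|,\qquad\|p_{k+1}\|_{C^2}\le4^{-N}\Lambda\|p_k\|_{C^2}+C_N\|p_k\|_{C^1}.
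\]
By interpolation there is $\delta>0$ such that the last term is at most $4^{-N}\|p_k\|_{C^2}$ unless $\sup|p_k|\ge\delta\|p_k\|_{C^2}$. In the latter case call $k$ \emph{active}.

The ratio $r_k=\|p_k\|_{C^2}/\inf|p_k|\ge1$ satisfies $r_{k+1}\le2\cdot4^{-N}\Lambda^2r_k$, with an extra factor $C_N'$ if $k$ is active. Let $n'=\lfloor\delta'n\rfloor$ and $\gamma\le\delta'/8$. By Hoeffding's inequality, w.h.p.
\[
0\le\log r_{n'}\le2\gamma n-n'+\#\{\text{active }k<n'\}\log C_N' .
\]
So a fixed positive proportion of the $k<n'$ are active.

If $q\not\equiv0$ is continuous, then $\int|q\wedge u^+|>0$. Otherwise $u^+$ would agree a.e.\ with a continuous line field on a dyadic interval, hence by invariance on $[0,1]$, and $E$ would be elementary. For active $k$, the function $p_k/\|p_k\|_{C^2}$ lies in a fixed compact subset of $C^0\setminus\{0\}$. Therefore
\[
F_k=\frac{|p_k\wedge u^+|(2^{kN}y\bmod1)}{\|p_k\|_{C^2}}
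\]
has conditional expectation at least $c$ at active times. By Lemma~\ref{lem:conc}, w.h.p.\ some $k<n'$ has $F_k\ge c'$. Undoing the $k$ steps gives $|p(y)\wedge u^+(y)|\ge c'C^{-Nn'}e^{-\gamma n}$. This exceeds $e^{-n}$ if $\delta'$ is small. Finally, decrease $\gamma$ below the exponential rate of the exceptional event.
\end{proof}

\section{Dimension and Smoothing at Fixed Energy}\label{sec:dim}

For $z=(y,\xi)$ define
\[
Z(z)=Z(z,\omega)=\frac{\ell(y)\cdot\xi^\perp}{\ell(y)\cdot\xi},
\]
and let $\rho_z$ be its law. This is the coordinate of $u^-(y,\omega)$ in the chart with pole $\xi$. Since $G_k\xi=e^{\sigma_k}\xi_k$ and $G_k\xi^\perp\in e^{-\sigma_k}\xi_k^\perp+\R\xi_k$, \eqref{eq:equiv} gives
\begin{equation}\label{eq:affine}
Z(z)=A_k+e^{-2\sigma_k}Z_k,\qquad Z_k=Z(z_k,S^k\omega),
\end{equation}
where $A_k$ is $\cF_k$-measurable. By Proposition~\ref{prop:ldt}(c),
\begin{equation}\label{eq:tails}
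\P(|Z(z)|>R)+\P\big(|Z(z)-Z(z')|>R\dist(z,z')\big)\le CR^{-c}.
\end{equation}

\subsection{Entropy dimension}
We write $\sH$ for Shannon entropy, $\sI$ for mutual information, and $[Z]_s=\lfloor e^sZ\rfloor$. In entropy computations $z$ has law $\varpi$ and is independent of $\omega$. Put
\[
\sH(s)=\sH([Z]_s\mid z),\qquad h=\sI(\omega_1;Z\mid z),\qquad d=h/2L .
\]
Part (a) below is Ledrappier's formula \cite{Le83} in our setting.

\begin{lemma}\label{lem:frost}
{\rm(a)} $\sH(s)=ds+o(s)$. In particular $d\le1$.

{\rm(b)} For every $\eps>0$, uniformly in $z$, we have $\rho_z\{a:\rho_z([a-r,a+r])>r^{d-\eps}\}\le Cr^c$.
\end{lemma}

\begin{proof}
(a) By the chain rule and \eqref{eq:affine}, $\sI(\omega_1,\dots,\omega_n;Z\mid z)=nh$. Also by \eqref{eq:affine},
\[
\sH([Z]_{s+2Ln}\mid z,\cF_n)=\sH(s)+O(1+\E|\sigma_n-Ln|).
\]
So $\sH(s+2Ln)-\sH(s)=\sI(\omega_1,\dots,\omega_n;[Z]_{s+2Ln}\mid z)+o(n)$, uniformly in $s$. The information tends to $nh$ as $s\to\infty$, and (a) follows.

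(b) Approximate the conditional law of $\omega_1$ given $(z,Z)$ by probability vectors $\phi(\cdot\mid z,a)$ that are Lipschitz in $(z,a)$ and bounded below. We can arrange $\E\log2\phi(\omega_1\mid z,Z)\ge h-\eps$. Now fix any $z$. For $a\in\R$ put
\[
\Phi(a)=\prod_{k<n}2\phi\big(\omega_{k+1}\mid z_k,\,e^{2\sigma_k}(a-A_k)\big).
\]
Then $\E\Phi(a)=1$ for each fixed $a$. We have $\log\Phi(Z)=\sum_{k<n}f_k$, where $f_k=\log2\phi(\omega_{k+1}\mid z_k,Z_k)$. For large $N$, uniform convergence to $\varpi$ gives $\E[f_{k+N}\mid\cF_k]\ge h-2\eps$.

Apply Lemma~\ref{lem:conc} to $F_k=f_{k+N}$; its hypothesis follows from \eqref{eq:affine} and \eqref{eq:tails}. We find that the event
\[
\mathcal E=\{\Phi(Z)\ge e^{(h-3\eps)n},\ \max_{k\le n}\sigma_k\le(L+\eps)n\}
\]
holds w.h.p. Let $r=e^{-(2L+3\eps)n}$. On $\mathcal E$, the inequality $|a-Z|\le r$ implies $\Phi(a)\ge c\,\Phi(Z)$. By Markov's inequality,
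\[
\P(\mathcal E,\ |Z-a|\le r)\le Ce^{-(h-3\eps)n}\le Cr^{d-C\eps}.
\]
An interval of length $2r$ with more than twice this mass receives at least half of its mass from $\mathcal E^c$. A covering argument shows that such intervals have total mass at most $C\P(\mathcal E^c)$. Rename $\eps$.
\end{proof}

\subsection{Smoothing}
We use the following theorem of Bourgain \cite{Bo}, in the form given in \cite[Proposition~3.2]{BD}.

\begin{theorem}\label{thm:BD}
For every $\delta>0$ there are $j_*\in\mathbb N$ and $\eps_*>0$ with the following property. Let $|\zeta|\ge1$, and let $\mu_1,\dots,\mu_{j_*}$ be measures on $[1,2]$ of mass at most one. Suppose
\[
(\mu_i\times\mu_i)\{|t-t'|\le r\}\le C_0r^\delta\qquad\text{for }|\zeta|^{-1}\le r\le|\zeta|^{-\eps_*}.
\]
Then $\big|\int e^{2\pi i\zeta t_1\cdots t_{j_*}}\,d\mu_1\cdots d\mu_{j_*}\big|\le C(C_0,\delta)|\zeta|^{-\eps_*}$.
\end{theorem}

Let $P_\eta$ be the Poisson kernel, and put $\Delta_\eta\rho=\eta\,\partial_\eta(P_\eta*\rho)$. The Fourier multiplier of $\Delta_\eta$ is $-\eta|\zeta|e^{-\eta|\zeta|}$, and its kernel is bounded by $P_\eta$. For measures of mass at most one, $\|\Delta_\eta\rho\|_1$ changes by $O(\delta)$ if we remove mass $\delta$ or move points by at most $\delta\eta$.

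\begin{proposition}\label{prop:smooth}
There is an integer $K$ such that for every $\beta>0$ there are $\eps,c>0$ with the following property, for all large $m$ and all $z$. Let $X$ be independent of $\omega$, with law $\theta$ supported in an interval of length $2e^{\eps m}$. Suppose $\theta(I)\le e^{-\beta m}$ for all intervals $I$ of length $e^{-m/2}$. Let $\big|\log|\tau|-2LKm\big|\le\eps m$, and let $\Theta$ be the law of $X+\tau Z(z)$.
\begin{enumerate}
\item[(a)] If $d=1$, then $\|\Delta_{e^{-m}}\Theta\|_1\le e^{-cm}$.
\item[(b)] If $d<1$, then $\Theta(\cL)\le e^{-cm}$ for every set $\cL$ whose intersection with each unit interval is covered by $e^{(d+\eps)m}$ intervals of length $e^{-m}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the scale is a product of conditionally independent factors.} Take $j_*,\eps_*$ from Theorem~\ref{thm:BD} with $\delta=\alpha/4$. Let $K=2j_*K_0$, with $K_0$ large, and let $k=Km$. Divide the first $k$ digits into blocks $W_1,V_1,\dots,W_{j_*},V_{j_*}$ of length $K_0m$. Let $\mathcal V=\sigma(V_1,\dots,V_{j_*})$.

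Put $\tilde z_0=z$. For $i\ge1$, let $\tilde z_i$ be the state reached from a fixed state with the digits $V_i$. Let $t_i=e^{2\sigma-4LK_0m}$, where $\sigma$ is the logarithmic growth from $\tilde z_{i-1}$ along $W_iV_i$. Given $\mathcal V$, the $t_i$ are independent. Write $t=\prod t_i$ and $\tilde z=\tilde z_{j_*}$. By Proposition~\ref{prop:ldt}(c),(d), if $K_0$ is large then w.h.p.
\begin{equation}\label{eq:prod}
e^{2\sigma_k-2Lk}=t\,(1+O(e^{-4m})),\qquad\dist(z_k,\tilde z)\le e^{-4m}.
\end{equation}
The event $\mathcal T$ that all $t_i\in[e^{-\eps m},e^{\eps m}]$ also holds w.h.p.

\emph{Step 2: Fourier decay of the scale.} Let $t_i'$ be obtained by resampling $W_i$. Let $(y,p)$ and $(y',p')$ be the base points and unnormalized vectors reached after the two copies of $W_i$, scaled together so that $\max(|p|,|p'|)=1$. Let $r\ge e^{-4m}$, and let $\ell$ be built from the digits starting with $V_i$. By \eqref{eq:rank}, outside an event of probability $Ce^{-4m}$, the inequality $|t_i/t_i'-1|\le r$ implies
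\[
|p\cdot\ell(y)\pm p'\cdot\ell(y')|\le Cr\quad\text{for one choice of sign.}
\]
This is a variable of kind (I) with coefficients of norm at least $c|y-y'|$. Also $\P(|y-y'|\le\sqrt r)\le C\sqrt r$. Proposition~\ref{prop:jets} therefore gives $\P(|t_i/t_i'-1|\le r)\le Cr^{\alpha/2}$.

By Markov's inequality, w.h.p.\ the conditional probability given $\mathcal V$ is at most $r^{\alpha/4}$ for all $i$ and all dyadic $r\in[e^{-4m},e^{-\eps m}]$. Restrict to such values of the $V_i$. Split the range of each $t_i$ dyadically and apply Theorem~\ref{thm:BD}. For small $\eps$ we get
\begin{equation}\label{eq:fourier}
\big|\E[\mathbf 1_{\mathcal T}\,e^{i\zeta t}\mid\mathcal V]\big|\le e^{-\eps_*m/10}\qquad(e^{m/5}\le|\zeta|\le e^{2m}).
\end{equation}

\emph{Step 3: an $L^2$ estimate.} Use \eqref{eq:tails} and Lemma~\ref{lem:frost}(b) at all dyadic $r\le e^{-\eps m}$. After removing mass $Ce^{-cm}$ from $\rho_{\tilde z}$, we get a measure $\rho'$ on $[-e^{\eps m},e^{\eps m}]$ with $\rho'(I)\le Ce^{\eps m}|I|^{d-\eps}$ for $|I|\le1$. Consequently,
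\begin{equation}\label{eq:energy}
\int_{|\zeta|\le R}|\widehat{\rho'}|^2\le Ce^{\eps m}R^{1-d+\eps}\qquad(R\ge1).
\end{equation}
Put $\tau_0=\tau e^{-2Lk}$. By \eqref{eq:affine}, \eqref{eq:tails} and \eqref{eq:prod}, up to mass $Ce^{-cm}$ and displacement $e^{-2m}$, $\Theta$ is an average over the first $k$ digits of translates of measures $\Theta'$ with
\[
\widehat{\Theta'}(\zeta)=\mathbf 1_{\mathcal T}\,\hat\theta(\zeta)\,\widehat{\rho'}(\tau_0\zeta/t).
\]
Each $\Theta'$ is supported in an interval of length $e^{C\eps m}$.

Write $|\hat\theta(\zeta)|^2=\iint e^{i\zeta(a-a')}d\theta\,d\theta$, and separate the pairs with $|a-a'|\le e^{-m/2}$. By \eqref{eq:fourier},
\[
\E\big[\mathbf 1_{\mathcal T}|\hat\theta(t\zeta/\tau_0)|^2\mid\mathcal V\big]\le3e^{-\beta'm}\qquad(e^{3m/4}\le|\zeta|\le e^{3m/2}),
\]
where $\beta'=\min(\beta,\eps_*/10)$. Since $\rho'$ is $\mathcal V$-measurable, a change of variables and \eqref{eq:energy} give
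\[
\E\int_{e^{4m/5}\le|\zeta|\le e^{(1+\eps)m}}|\widehat{\Theta'}|^2\le e^{(1-d-\beta'+C\eps)m},\qquad\int_{|\zeta|\le e^{4m/5}}|\widehat{\Theta'}|^2\le e^{(\frac45(1-d)+C\eps)m}.
\]
Higher frequencies are negligible after convolution with $P_{e^{-m}}$. Neither $C$ nor $\beta'$ depends on $\eps$.

If $d=1$, then $\E\|\Delta_{e^{-m}}\Theta'\|_2^2\le e^{C\eps m}(e^{-\beta'm}+e^{-2m/5})$. Apply Cauchy--Schwarz on the unit neighborhood of the supporting interval. The rest of the line contributes $O(e^{-m})$. This proves (a).

If $d<1$, then $\E\|P_{e^{-m}}*\Theta'\|_2^2\le e^{(1-d-\beta''+C\eps)m}$, where $\beta''=\min(\beta',(1-d)/5)$. The $e^{-m}$-neighborhood of the relevant part of $\cL$ has measure at most $e^{(d-1+C\eps)m}$. Cauchy--Schwarz proves (b).
\end{proof}

\subsection{Full dimension}

\begin{proposition}\label{prop:one}
If $2L\le\log2$, then $d=1$.
\end{proposition}

\begin{proof}
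Suppose $d<1$. Let $W=(\omega_1,\dots,\omega_n)$ and $\omega'=S^n\omega$.

\emph{Separation.} Two distinct words $W$ lead from $y$ to points $\bar y,\bar y'$ at distance at least $2^{-n}$. Let $G,G'$ be their matrices. For the same $\omega'$, the corresponding values of $Z$ differ by at least $C^{-n}|G^T\ell(\bar y,\omega')\wedge G'^T\ell(\bar y',\omega')|$. This is a variable of kind (II) with coefficients of norm at least $c2^{-n}$. Apply Proposition~\ref{prop:jets} and sum over the pairs of words. For $s_1=C_1n$ with $C_1$ large, w.h.p.\ all $2^n$ values of $[Z]_{s_1}$ are distinct. Hence
\begin{equation}\label{eq:sep}
\sH([Z]_{s_1}\mid z,\omega')\ge n\log2-o(n).
\end{equation}

\emph{Convolution structure.} Let $k_0=\lfloor\kappa n\rfloor$, with $\kappa$ small. Let $z_k',\sigma_k'$ belong to the chain driven by $\omega'$ from a fixed state. By Proposition~\ref{prop:ldt}(d), w.h.p.\ $\sigma_{n+k}-\sigma_k'$ varies by $O(e^{-ck_0})$ over $k\ge k_0$. Let $\vartheta$ be its value at $k_0$, rounded to a multiple of $e^{-ck_0}$. Then $\sH(\vartheta)\le C\kappa n$. Let $m=\lfloor\kappa'n\rfloor$ with $\kappa'\ll\kappa$. By \eqref{eq:affine} and \eqref{eq:tails}, for $k_0\le k\le Cn$ we have w.h.p.
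\begin{equation}\label{eq:conv}
Z=A_{n+k}+e^{-2\vartheta-2\sigma_k'}Z(z_k',S^k\omega')+O\big(e^{-2L(n+k+Km)-2m}\big).
\end{equation}

\emph{Choice of scale.} Put $s_0=2L(n+k_0+Km)$. Lemma~\ref{lem:frost}(a) gives $\sH(s_0)\le(d\log2+C\kappa)n$. By \eqref{eq:sep}, for small $\kappa$,
\[
\sH([Z]_{s_1}\mid[Z]_{s_0},\vartheta,z,\omega')\ge\tfrac12(1-d)n\log2 .
\]
Apply the chain rule in steps of $m/2$. We obtain $\beta>0$, independent of $n$, and $s\in[s_0,s_1]$ with
\[
\sH([Z]_{s+m/2}\mid[Z]_s,\vartheta,z,\omega')\ge4\beta m .
\]
Choose $k\ge k_0$ with $s=2L(n+k+Km)+O(1)$. Put $A=A_{n+k}$, and let $\mathcal A$ be generated by $[A]_s,\vartheta,z,\omega_1',\dots,\omega_k'$.

Given $(\vartheta,z,\omega')$, the middle term of \eqref{eq:conv} is constant. The exceptional event costs entropy $o(n)$, since $W$ has only $2^n$ values. Dropping part of the conditioning, we get $\sH([A]_{s+m/2}\mid\mathcal A)\ge3\beta m$.

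Given $\mathcal A$, the variable $[A]_{s+m/2}$ takes $O(e^{m/2})$ values. So with probability bounded below, it takes a value of conditional probability at most $e^{-2\beta m}$. Call this event $\mathcal E$. Discard the part of $\mathcal E$ on which $\P(\mathcal E\mid\mathcal A)$ is below a small constant; we still have $\P(\mathcal E)\ge c$. Given $\mathcal A$ and $\mathcal E$, the variable $X=e^sA$ satisfies the hypotheses of Proposition~\ref{prop:smooth} and is independent of $S^k\omega'$. The $\mathcal A$-measurable number $\tau=e^{s-2\vartheta-2\sigma_k'}$ is admissible w.h.p.

\emph{Contradiction.} Take $\eps$ from Proposition~\ref{prop:smooth}. By Lemma~\ref{lem:frost}, $-s^{-1}\log\P([Z]_s\mid z)\to d$ in probability: part (b) gives the lower bound, and the mean tends to $d$. Let $\cL_z$ be the set of $a$ such that
\[
\rho_z\big([a-3e^{-s},a+3e^{-s}]\big)\le e^{-ds+\eps m/3},\qquad\rho_z\{a':[a']_{s+m}=[a]_{s+m}\}\ge e^{-d(s+m)-\eps m/3}.
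\]
Since $m\asymp s$, we have $Z\in\cL_z$ with probability $1-o(1)$. The $e^{-m}$-neighborhood of $e^s\cL_z$ satisfies the hypothesis of Proposition~\ref{prop:smooth}(b). So \eqref{eq:conv} gives $\P(\mathcal E,\ Z\in\cL_z)=o(1)$, a contradiction.
\end{proof}

Theorem~\ref{thm:dim} follows from Propositions~\ref{prop:elem} and~\ref{prop:one}, Lemma~\ref{lem:frost}(b), and the Borel--Cantelli lemma. We now combine the two half-lines.

\begin{proposition}\label{prop:fixed}
Suppose $2L\le\log2$. There are $\eps_1,c>0$ such that the following holds for all large $m$ and all $z$. Let $p,q:[0,1]\to\R^2$ and $\tau\in\R$ satisfy
\[
\|p\|_{C^2},\ \|q\|_{C^2},\ \sup|p\wedge q|^{-1}\le e^{\eps_1m},\qquad\big|\log|\tau|-2LKm\big|\le\eps_1m .
\]
Let $y$ be uniform and independent of $\omega$. Then the law $\Theta$ of
\[
\frac{p(y)\wedge u^+(y)}{q(y)\wedge u^+(y)}+\tau Z(z,\omega)
\]
satisfies $\|\Delta_{e^{-m}}\Theta\|_1\le e^{-cm}$.
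\end{proposition}

\begin{proof}
Call the quotient $X$. Take $\beta=\gamma/4$ and a corresponding $\eps\le\gamma/10$ in Proposition~\ref{prop:smooth}. Let $\eps_1\ll\gamma\eps$. If $|X|>e^{\eps m}$, then $|q\wedge u^+|\le e^{-\eps m/2}$. By Proposition~\ref{prop:curve} this event is exponentially unlikely, and we condition on its complement.

If $|X-a|\le e^{-m/2}$ with $|a|\le e^{\eps m}$, then $|(p-aq)\wedge u^+|\le e^{-m/3}$. Moreover $\inf|p-aq|\ge e^{-2\eps_1m}$. By Proposition~\ref{prop:curve}, this event has probability at most $e^{-\gamma m/3}$. Now apply Propositions~\ref{prop:one} and~\ref{prop:smooth}(a).
\end{proof}

\section{Finite-Volume Eigenvalues}\label{sec:box}

\subsection{A criterion for absolute continuity}
Suppose that $d\cN$ has a nonzero singular part $\cN_s$. By Proposition~\ref{prop:elem} and countable subadditivity, there is a bounded set $\cG$ of non-elementary energies, of positive outer $\cN_s$-measure, with two properties. First, the constants in Propositions~\ref{prop:ldt}(c),(e) and~\ref{prop:jets} are uniform on $\cG$. Second, one of the following holds.
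\begin{enumerate}
\item[(A)] On $\cG$, $L$ is bounded away from zero, $2L\le\log2$, and Proposition~\ref{prop:fixed} holds with the same $K$, $\eps_1$, $c$ and threshold for $m$.
\item[(B)] On $\cG$, $2L\ge\log2+4c_1$ for some $c_1\in(0,\frac14\log2)$.
\end{enumerate}

We fix $\eps>0$, small in terms of these uniform constants and of $b,w$. We write $X\lesssim Y$, or $X=O^*(Y)$, if $|X|\le e^{C\eps n}Y$ for large $n$, where $C$ depends only on the same data. We write $X\approx Y$ if $X\lesssim Y\lesssim X$.

For $E_*\in\cG$, choose first a large integer $M_0=M_0(E_*)$, and then small intervals $U_j=(E_*-jr_*,E_*+jr_*)$, $1\le j\le4$. We require that Lemma~\ref{lem:upper} and Proposition~\ref{prop:ldt}(a) hold on $\overline{U_4}$ with $L=L(E_*)$ and error $\eps n$, for all lengths up to $3M_0n$. Countably many of the intervals $U_1$ cover $\cG$. So we can fix $E_*$ such that $\cG\cap U_1$ has positive outer $\cN_s$-measure. Replace $\cG$ by a countable dense subset of $\cG\cap U_1$. Then $\cN_s(\overline\cG)>0$. From now on $L=L(E_*)$.

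We will prove that, for small $\eta$,
\begin{equation}\label{eq:goal}
\int_{\dist(E,\cG)\le\eta}|\Delta_\eta\,d\cN|(E)\,dE\le\eta^c .
\end{equation}
This gives a contradiction. Indeed,
\[
\frac{d\cN(\overline\cG\cap[E-\eta,E+\eta])}{2\pi\eta}\le(P_1*d\cN)(E)+\int_0^1\mathbf 1_{\dist(E,\cG)\le t}\,|\Delta_t\,d\cN|(E)\,\frac{dt}t .
\]
The right side does not depend on $\eta$, and it is integrable by \eqref{eq:goal}. So $d\cN$ is absolutely continuous on $\overline\cG$.

\subsection{Decay and spacing}
Let $(\iota_i)_{i\in\Z}$ be independent fair digits, and put $x_i=\sum_{k\ge0}\iota_{i+k}2^{-k-1}$. Then $d\cN$ is the expected spectral measure at site $0$ of the whole-line operator. Write $T_{i,l}(E)=g(x_i)\cdots g(x_{l-1})$.

Let $M=M_0n$. Restrict $J$ to $[-M,M]$ with the boundary conditions $\psi_{M+1}=0$ and $\psi_{-M-1}=\varsigma\psi_{-M}$, where $\varsigma$ is an independent uniform variable in $[0,1]$. Let $e_\pm$ be the corresponding unit boundary vectors. Eigenfunctions are real and normalized by $\sum w(x_i)\psi_i^2=1$. The spectral measure at $0$ is $\mu=\sum_\lambda w(x_0)\psi_0^2\,\delta_\lambda$.

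If $M_0$ is large, then
\begin{equation}\label{eq:volume}
|\Delta_\eta(d\cN-\E\mu)|\le e^{-n}\quad\text{on }U_2,\qquad\text{for small }\eta\ge e^{-2n}.
\end{equation}
To see this, recall that the Weyl disc at $E+i\eta$ has radius at most $C/(\eta\sum_i|p_i|^2)$, where the $p_i$ are the polynomials of the first kind. The polynomials of the second kind are bounded by $C|p_i|/\eta$. All these polynomials have real zeros, so their moduli increase with $\eta$. Hence the Green's functions at $0$ in finite and infinite volume differ by at most
\[
C\eta^{-5}\big(\|T_{1,M}(E)\|^{-2}+\|T_{-M+1,0}(E)\|^{-2}\big).
\]
Now use Proposition~\ref{prop:ldt}(a) at $E_*$ with tolerance $L/2$, and Cauchy's estimate.

\begin{lemma}\label{lem:box}
There is an event $\Omega$, holding w.h.p., on which the following are true.
\begin{enumerate}
\item[(a)] $\|T_{i,l}(E)\|\lesssim e^{L(l-i)}$ for all $E\in U_4$ and $-M\le i\le l\le M+1$. This remains true for any values of the digits at positions $\ge l$.
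\item[(b)] Distinct eigenvalues in $U_4$ are at distance $\gtrsim1$.
\item[(c)] If an eigenvalue lies in $U_4$ and $|\psi_0|\ge\frac12e^{-\eps n}$, then $|\vec\psi_i|\approx e^{-L|i|}$ for $-M\le i\le M+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Lemma~\ref{lem:upper}. For the rest we eliminate double resonances, as in \cite{BS,JZ}. Let $\tilde T$ be defined with each $x_i$ truncated to $k=\lceil C\eps n\rceil$ digits. By Lemma~\ref{lem:upper} and telescoping, w.h.p.\ $\|T_{i,l}-\tilde T_{i,l}\|\le e^{L(l-i)-4\eps n}$. Define subsets of $\overline{U_4}$ by
\[
\mathcal B_i^-=\{|\tilde T_{-M,i}^{-1}e_-|\le e^{L(M+i)-3\eps n}\},\qquad\mathcal B_i^+=\{|\tilde T_{i,M+1}e_+|\le e^{L(M+1-i)-3\eps n}\}.
\]
Each is a union of $O(n)$ closed intervals. A fixed energy belongs to one of these sets with probability at most $Ce^{-cn}$. For $\mathcal B_i^+$ this is Proposition~\ref{prop:ldt}(a). For $\mathcal B_i^-$ use also that $\P_\varsigma(|T^{-1}e_-|\le r\|T\|)\le Cr$.

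The sets $\mathcal B_i^-$ and $\mathcal B_{i+k}^+$ are independent. If they meet, one contains the left endpoint of a component of the other. So w.h.p.\ they are disjoint for every $i$.

Given an eigenvalue $\lambda\in U_4$, consider the first $i$ with $\lambda\in\mathcal B_i^-$, or $i=M+1$ if there is none. The eigenfunction grows at the full rate from the left end up to $i-1$, and from the right end down to $\min(i+k,M+1)$. Since it is bounded,
\begin{equation}\label{eq:ends}
|\vec\psi_{-M}|\,|\vec\psi_{M+1}|\lesssim e^{-2LM}.
\end{equation}

The eigenvalues are the zeros of $\mathsf W(E)=e_-\wedge T_{-M,M+1}(E)e_+$. By (a), $|\mathsf W''|\lesssim e^{2LM}$ on $U_4$. By Green's identity and \eqref{eq:ends}, $|\mathsf W'(\lambda)|=(|\vec\psi_{-M}||\vec\psi_{M+1}|)^{-1}\gtrsim e^{2LM}$. This proves (b).

In case (c), part (a) shows that each factor in \eqref{eq:ends} is $\gtrsim e^{-LM}$. So each is $\approx e^{-LM}$. Applying (a) from the ends gives the upper bound, and applying it between $i$ and $0$ gives the lower bound.
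\end{proof}

\subsection{Resampling}
Fix $j_\pm\in[\kappa n,\infty]$, where $\kappa>0$ is a constant chosen before $\eps$. Start with a configuration, whose data we mark with a star. Keep $\varsigma$ and the digits in $[-j_-,j_+)$, and resample the other digits. The new configuration has the same law.

Call an eigenpair $(\lambda^*,\psi^*)$ \emph{central} if $\lambda^*\in U_3$ and $|\psi_0^*|\ge e^{-\eps n}$. By Lemma~\ref{lem:box}(c), on $\Omega^*$ it is an approximate eigenpair of the new operator, with error
\[
O^*(\varrho),\qquad\varrho=e^{-Lj_-}+e^{-Lj_+}+2^{-j_+}.
\]
By Lemma~\ref{lem:box}(b), on $\Omega\cap\Omega^*$ there is a unique new eigenpair $(\lambda,\psi)$ with
\begin{equation}\label{eq:match}
|\lambda-\lambda^*|+\|\psi-\psi^*\|\lesssim\varrho .
\end{equation}
It satisfies Lemma~\ref{lem:box}(c), and the correspondence is injective. By symmetry, every new eigenpair with $\lambda\in U_2$ and $|\psi_0|\ge2e^{-\eps n}$ arises in this way.

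Define a measure $\P^\star$ of mass at most one by
\[
\E^\star f=\E\Big[\mathbf 1_{\Omega^*}\sum_{\lambda^*\text{ central}}w(x_0^*)(\psi_0^*)^2f\Big].
\]
Under $\P^\star$ the new digits are still fair and independent of the starred data. There are only $2M+1$ eigenvalues. So for every function $f$ of the new configuration and eigenpair, with $|f|\le1$ and $f=0$ for $\lambda\notin U_2$,
\begin{equation}\label{eq:transfer}
\E\sum_\lambda w(x_0)\psi_0^2\,f=\E^\star[\mathbf 1_\Omega f]+O(e^{-cn}).
\end{equation}

Let $e^{-2n}\le\eta\le\varrho$. Eigenvalues with $\dist(\lambda^*,\cG)>\varrho^{1/2}$ contribute $O(\eta\varrho^{-1/2})$ to the integral in \eqref{eq:goal}. Those outside $U_2$ contribute $O(\eta)$. By \eqref{eq:volume} and \eqref{eq:transfer}, it suffices to prove the following statement for every small $\eta$, with a suitable choice of $n$ and $j_\pm$.

\smallskip\noindent$(\ast)$ \emph{Outside an event of $\P^\star$-measure $Ce^{-cn}$, if $\dist(\lambda^*,\cG)\le\varrho^{1/2}$, then $|\lambda-\hat\lambda|\le\eta e^{-cn}$. Here $\hat\lambda$ is a variable whose conditional law $\Theta$, given the starred data, satisfies $\|\Delta_\eta\Theta\|_1\le e^{-cn}$.}

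\smallskip
To pass from an eigenvalue to a fixed energy, we use the following fact. If $T,T'\in SL_2(\R)$ and $\xi,u$ are unit vectors, then
\begin{equation}\label{eq:freeze}
|T'u|\le1\quad\Longrightarrow\quad|\xi\wedge u|=|T'\xi\wedge T'u|\le|T\xi|+\|T-T'\| .
\end{equation}

\section{Proof of Absolute Continuity}\label{sec:proof}

\subsection{Case (A): $2L\le\log2$}
Let $m=\lfloor\delta n\rfloor$, $j_+=n$ and $j_-=j=n-Km$. The constant $\delta\le1/2K$ is chosen below. Given $\eta$, choose $n$ so that $\eta\asymp e^{-2Ln-m}$. Put
\[
t=e^{-2Ln},\qquad t_-=e^{-2Lj}.
\]
Then $2^{-n}\le t\le t_-$ and $\varrho\le3e^{-Lj}$. The new data are the uniform variable $y=x_n$ and the digits $\omega$ to the left of $-j$. For $-j\le i\le n$ we have $x_i=x_i^*+2^{i-n}(y-y^*)$. Let $T_{i,l}(y)$ denote the new transfer matrices in this range, at energy $\lambda^*$.

\smallskip\noindent$\bullet$ \textbf{The eigenvalue shift.}
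Let $e$ be the direction of $\vec\psi_0^*$, and use the chart $\chi(\xi)=(e\wedge\xi)/(e\cdot\xi)$. Let $\phi^+$ and $\phi^-$ solve the new equation at energy $\lambda^*$, with $\vec\phi^+_n=\vec\psi_n$ and $\vec\phi^-_{-j}=\vec\psi_{-j}$. By Lemma~\ref{lem:box} and \eqref{eq:match}, $|\vec\phi_i^\pm-\vec\psi_i|\lesssim\varrho e^{-L|i|}$ on $[0,n]$ and $[-j,0]$, respectively. Green's identity gives
\[
\vec\psi_0\wedge\vec\phi_0^+=-(\lambda-\lambda^*)\sum_{0\le i<n}w(x_i)\psi_i\phi_i^+,\qquad\vec\psi_0\wedge\vec\phi_0^-=(\lambda-\lambda^*)\sum_{-j\le i<0}w(x_i)\psi_i\phi_i^- .
\]
The two sums add up to $1+O^*(\varrho)$. Let $\xi_+,\xi_-$ be the directions of $\vec\psi_n,\vec\psi_{-j}$. Then
\begin{equation}\label{eq:shift}
\lambda-\lambda^*=|\vec\psi_0^*|^2\Big[\chi\big(T_{-j,0}(y)^{-1}\xi_-\big)-\chi\big(T_{0,n}(y)\xi_+\big)\Big](1+O^*(\varrho)).
\end{equation}

\smallskip\noindent$\bullet$ \textbf{The right half.}
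We have $|T_{0,i}(y^*)^{-1}e|\lesssim e^{-Li}$. Since $2L\le\log2$,
\[
\sum_{0\le k<i}e^{L(i-k)}\,2^{k-n}\,e^{-Lk}\lesssim e^{-Li}\qquad(0\le i\le n).
\]
Variation of constants and Lemma~\ref{lem:box}(a) now give $|\partial_y^rT_{0,i}(y)^{-1}e|\lesssim e^{-Li}$ for all $y$, successively for $r=0,1,2$. Put $p=t^{-1/2}T_{0,n}^{-1}e$ and $q=-t^{1/2}T_{0,n}^{-1}e^\perp$. Then
\[
\chi(T_{0,n}(y)\xi)=t\,\frac{p(y)\wedge\xi}{q(y)\wedge\xi},\qquad\|p\|_{C^2},\|q\|_{C^2}\lesssim1,\qquad|p\wedge q|=1 .
\]
Moreover, $|q(y)\wedge\xi_+|=t^{1/2}|e\cdot\vec\phi_0^+|/|\vec\psi_n|\gtrsim1$.

\smallskip\noindent$\bullet$ \textbf{The left half.}
The matrix $T_{-j,0}(y)^{-1}T_{-j,0}(y^*)$ is a product of factors
\[
I+\big(v(x_{-i})-v(x_{-i}^*)\big)N_i,\qquad1\le i\le j,
\]
with constant matrices $\|N_i\|\lesssim e^{2Li}$. Since $x_{-i}-x_{-i}^*=2^{-n-i}(y-y^*)$, this product is $I+O^*(t)$ in $C^2$. Therefore
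\[
\chi\big(T_{-j,0}(y)^{-1}\xi_-\big)=tf(y)+t_-\frac{p_-\wedge\xi_-}{q_-\wedge\xi_-}\,(1+O^*(t)),\qquad\|f\|_{C^2}\lesssim1 .
\]
Here $p_-=t_-^{-1/2}T_{-j,0}(y^*)e$ and $q_-=-t_-^{1/2}T_{-j,0}(y^*)e^\perp$ are constant vectors. As on the right, $|p_-|\approx|q_-|\approx1$, $|p_-\wedge q_-|=1$ and $|q_-\wedge\xi_-|\gtrsim1$.

\smallskip\noindent$\bullet$ \textbf{Freezing the energy.}
Choose $E_0\in\cG$ within $2\varrho^{1/2}$ of $\lambda^*$, as a function of the starred data. Apply \eqref{eq:freeze} to the $r=\lfloor c'n\rfloor$ outward steps from $n$ and from $-j$. For $T$ take the true transfer matrices at $\lambda$. For $T'$ take those at $E_0$, with base point $x_{-j}^*$ on the left.

For small $c'$ we have $\|T-T'\|\le C^r\varrho^{1/2}\le e^{-Lr}$. Lemma~\ref{lem:box}(c) gives $|T\xi_\pm|\lesssim e^{-Lr}$. Proposition~\ref{prop:ldt}(a),(e) give $|T'u^\pm|\le1$ w.h.p. So for some $c_0\in(0,L/2)$, independent of $\delta$ and $\eps$, we have w.h.p.
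\[
|\xi_+\wedge u^+(y)|+|\xi_-\wedge u^-(x_{-j}^*,\omega)|\le e^{-c_0n},
\]
where $u^\pm$ are taken at $E_0$. Substitute these directions in \eqref{eq:shift}. The total error is $O^*(t_-e^{-c_0n})$. Choose $\delta$ with $(2LK+1)\delta\le c_0/2$. Then the error is at most $\eta e^{-c_0n/3}$.

With $z=(x_{-j}^*,q_-/|q_-|)$, the quotient $(p_-\wedge u^-)/(q_-\wedge u^-)$ equals a constant plus $\pm|q_-|^{-2}Z(z,\omega)$. Thus we may take
\[
\hat\lambda=\text{const}+\eta e^m\Big[\frac{\tilde p(y)\wedge u^+(y)}{q(y)\wedge u^+(y)}+\tau Z(z,\omega)\Big],\qquad\tilde p=\frac{|\vec\psi_0^*|^2t}{\eta e^m}\,(fq-p),\quad|\tau|\approx e^{2LKm}.
\]
The constant and $\tilde p,q,\tau,z$ depend only on the starred data. Since $|L(E_0)-L|\le\eps$, the hypotheses of Proposition~\ref{prop:fixed} hold at $E_0$ once $\eps\ll\eps_1\delta$. This proves $(\ast)$ in case (A).

\subsection{Case (B): $2L>\log2$}
Take $j_+=n$ and $j_-=\infty$, and choose $n$ so that $\eta\asymp2^{-n}e^{-2c_1n}$. Then $\varrho^2\le4\cdot2^{-n}e^{-4c_1n}$. Define the velocity of an eigenpair by
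\[
D=\sum_{|i|\le M}2^iv_\lambda'(x_i)\psi_i^2 .
\]
Green's identity reads
\begin{equation}\label{eq:green}
(\lambda-\lambda^*)\sum_iw(x_i)\psi_i\psi_i^*=\sum_i\big(v_{\lambda^*}(x_i)-v_{\lambda^*}(x_i^*)\big)\psi_i\psi_i^* .
\end{equation}
Replacing $\psi$ by $\psi^*$ on the right costs $O^*(\varrho^2)$, by \eqref{eq:match} and Cauchy--Schwarz. The terms with $i>n$ and the second-order Taylor remainders for $i\le n$ are also $O^*(\varrho^2)$. With $y=x_n$ we obtain
\[
\lambda=\hat\lambda+O^*(\varrho^2),\qquad\hat\lambda=\lambda^*+2^{-n}D^*(y-y^*).
\]
The error is at most $\eta e^{-c_1n}$. If $|D^*|\ge e^{-c_1n}$, then $\hat\lambda$ is uniform on an interval of length at least $c\eta e^{c_1n}$. Its law then satisfies $\|\Delta_\eta\Theta\|_1\le Cne^{-c_1n}$. Since $\varrho^{1/2}\le2^{-n/5}$, statement $(\ast)$ follows from the next lemma.

\begin{lemma}\label{lem:velocity}
In case {\rm(B)},
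\[
\E\sum_\lambda w(x_0)\psi_0^2\ \mathbf 1\big\{\dist(\lambda,\cG)\le2^{-n/5},\ |D|<e^{-c_1n}\big\}\le Ce^{-cn}.
\]
\end{lemma}

\begin{proof}
We resample again, this time with $j_-=k=\lceil\kappa n\rceil$ and $j_+=\infty$, where $\kappa$ is small. Put $t=e^{-2Lk}$ and $s=\lambda-\lambda^*$. By \eqref{eq:green} and Lemma~\ref{lem:box}(c), $|s|\lesssim t$. By \eqref{eq:transfer}, it suffices to bound the conditional probability of $\Omega\cap\{|D|<e^{-c_1n}\}$ when there is $E_0\in\cG$ with $|E_0-\lambda^*|\lesssim t$. Let $y=x_{-k}$, let $\omega$ be the new digits, and let $\xi$ be the direction of $\vec\psi_{-k}$.

\smallskip\noindent$\bullet$ \textbf{The sites $i\ge-k$.}
Here the coefficients are unchanged. So $\psi$ is a multiple, of size $\approx1$, of the solution $\phi(s)$ at energy $\lambda^*+s$ with $\vec\phi_{M+1}=\vec\psi^*_{M+1}$. Lemma~\ref{lem:box} gives $|\partial_s^r\vec\phi_i|\lesssim e^{-Li}$ for $r\le2$ and $i\ge-k$. With $\dot\phi=\partial_s\phi(0)$,
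\[
\phi_i(s)=\psi_i^*+s\dot\phi_i+O^*(t^2e^{-Li}),\qquad|\phi_i(s)|\lesssim e^{-L|i|}.
\]
Since $\sum_i2^ie^{-Li}e^{-L|i|}\le C$, it follows that
\[
\sum_{i\ge-k}2^iv_\lambda'(x_i)\phi_i(s)^2=\mathsf P(s)+O^*(t^2),
\]
where $\mathsf P$ is a polynomial of degree at most two, determined by the starred data.

The vectors $\vec\psi^*_{-k}$ and $t\,\partial_s\vec\phi_{-k}(0)$ have norms $\lesssim t^{1/2}$. By Green's identity their determinant has size $\approx t$, so they form a basis. Hence there is a quadratic form $Q$, determined by the starred data, with
\[
\mathsf P(s)=Q\big(\vec\psi^*_{-k}+s\,\partial_s\vec\phi_{-k}(0)\big).
\]
The argument of $Q$ is $\vec\phi_{-k}(s)+O^*(t^{3/2})$, and $|\vec\phi_{-k}(s)|\approx t^{1/2}$. Therefore
\begin{equation}\label{eq:D}
\frac D{|\vec\psi_{-k}|^2}=Q(\xi)+2^{-k}\Sigma+O^*\big(t(1+\|Q\|)\big),\qquad\Sigma=\sum_{r=1}^{M-k}2^{-r}v_\lambda'(y_r)\frac{\psi_{-k-r}^2}{|\vec\psi_{-k}|^2}.
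\end{equation}

\smallskip\noindent$\bullet$ \textbf{The sites $i<-k$.}
Take $\ell$, $u^-$ and $G_r$ at the energy $E_0$. As in case (A), \eqref{eq:freeze} gives $|\xi\wedge u^-(y,\omega)|\le e^{-c_2k}$ w.h.p., with $c_2$ independent of $\kappa$ and $\eps$. Differentiating \eqref{eq:equiv} and iterating gives, with $e_2=(0,1)^T$,
\[
\frac{\ell\wedge\ell'}{|\ell|^2}(y,\omega)=\sum_{r=1}^R2^{-r}v_{E_0}'(y_r)\,(e_2\cdot G_ru^-)^2+2^{-R}|G_Ru^-|^2\,\frac{\ell\wedge\ell'}{|\ell|^2}(y_R,S^R\omega).
\]
Let $R$ be a small fixed fraction of $k$. The last term is at most $2^{-R/2}$ w.h.p., by Proposition~\ref{prop:ldt}(c),(e). The terms of $\Sigma$ with $r>R$ add up to $O^*(2^{-R})$. The first $R$ terms of the two sums differ by $O^*(C^R(e^{-c_2k}+t))$. So for some $c_3>0$, w.h.p.
\[
\Sigma=\frac{\ell\wedge\ell'}{|\ell|^2}(y,\omega)+O(e^{-c_3k}).
\]

\smallskip\noindent$\bullet$ \textbf{Conclusion.}
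We have $t\le2^{-k}e^{-4c_1k}$. Choose $\kappa$ so small that $e^{-c_1n}\le t^2$, and take $\eps\ll\kappa$. Suppose $|D|<e^{-c_1n}$. Multiplying \eqref{eq:D} by $|\ell(y)|^2\le1$, we get, outside the exceptional events above,
\[
\big|Q(\ell(y)^\perp)+2^{-k}\,\ell(y)\wedge\ell'(y)\big|\le e^{-ck}\max(\|Q\|,2^{-k}).
\]
The left side is a variable of kind (II) whose coefficients do not depend on $\omega$. By Proposition~\ref{prop:jets}, this event has conditional probability at most $Ce^{-c\alpha k}$.
\end{proof}

Thus $(\ast)$ holds in both cases, and so does \eqref{eq:goal}. Hence $\cN_s=0$, and Theorem~\ref{thm:main} is proved.

\appendix

\section{Proof of the concentration inequality}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
We may assume $|F_k|\le1$. Put $F_k^j=\E[F_k\mid\cF_{k+j}]$, and fix a large $N$. Call $[k,k+j)$ \emph{bad} if $j>N$ and $|F_k^j-F_k^{j-1}|>e^{-c_0j/2}$. This event is $\cF_{k+j}$-measurable, and its conditional probability given $\cF_k$ is at most $Ce^{-c_0j/2}$. If no bad interval starts at $k$, then $|F_k-F_k^N|\le\eps/4$.

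Suppose that bad intervals start at $\eps n/8$ or more values of $k<n$. Choosing them greedily from the left, we get disjoint bad intervals of total length at least $\eps n/8$. Summing over all such families bounds the probability by
\[
e^{-c_0\eps n/32}\Big(1+\sum_{j>N}Ce^{-c_0j/4}\Big)^n,
\]
which is exponentially small for large $N$. So w.h.p.\ $\sum_{k<n}|F_k-F_k^N|\le\eps n/2$.

Along each residue class of $k$ modulo $N$, the variables $F_k^N-F_k^0$ are bounded martingale differences. Azuma's inequality completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARW} A.~Algom, F.~Rodriguez Hertz, Z.~Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem{AD} A.~Avila, D.~Damanik, \emph{Absolute continuity of the integrated density of states for the almost Mathieu operator with non-critical coupling}, Invent. Math. 172 (2008).

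\bibitem{ADZ1} A.~Avila, D.~Damanik, Z.~Zhang, \emph{Schr\"odinger operators with potentials generated by hyperbolic transformations: I. Positivity of the Lyapunov exponent}, Invent. Math. 231 (2023).

\bibitem{ADZ2} A.~Avila, D.~Damanik, Z.~Zhang, \emph{Schr\"odinger operators with potentials generated by hyperbolic transformations: II. Large deviations and Anderson localization}, arXiv:2402.00215.

\bibitem{Bo} J.~Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).

\bibitem{BD} J.~Bourgain, S.~Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).

\bibitem{BS} J.~Bourgain, W.~Schlag, \emph{Anderson localization for Schr\"odinger operators on $\Z$ with strongly mixing potentials}, Comm. Math. Phys. 215 (2000).

\bibitem{CKM} R.~Carmona, A.~Klein, F.~Martinelli, \emph{Anderson localization for Bernoulli and other singular potentials}, Comm. Math. Phys. 108 (1987).

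\bibitem{CS} V.~Chulaevsky, T.~Spencer, \emph{Positive Lyapunov exponents for a class of deterministic potentials}, Comm. Math. Phys. 168 (1995).

\bibitem{FK} H.~Furstenberg, Y.~Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983).

\bibitem{GS} M.~Goldstein, W.~Schlag, \emph{Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues}, Geom. Funct. Anal. 18 (2008).

\bibitem{Ho} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

\bibitem{HS} M.~Hochman, B.~Solomyak, \emph{On the dimension of Furstenberg measure for $SL_2(\R)$ random matrix products}, Invent. Math. 210 (2017).

\bibitem{JZ} S.~Jitomirskaya, X.~Zhu, \emph{Large deviations of the Lyapunov exponent and localization for the 1D Anderson model}, Comm. Math. Phys. 370 (2019).

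\bibitem{Le83} F.~Ledrappier, \emph{Une relation entre entropie, dimension et exposant pour certaines marches al\'eatoires}, C. R. Acad. Sci. Paris 296 (1983).

\bibitem{Le86} F.~Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in Lyapunov Exponents, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem{Li} J.~Li, \emph{Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{LWZ} L.~Li, W.~Wang, S.~Zhang, \emph{One-dimensional divergence-type Jacobi operators driven by the doubling map}, arXiv:2608.22626.

\bibitem{MM} F.~Martinelli, L.~Micheli, \emph{On the large-coupling-constant behavior of the Liapunov exponent in a binary alloy}, J. Stat. Phys. 48 (1987).

\bibitem{PWP} Y.~Peng, C.~Wang, D.~Piao, \emph{Anderson localization for Schr\"odinger operators with monotone potentials generated by the doubling map}, arXiv:2604.02839.

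\bibitem{RS} H.~Ren, W.~Shen, \emph{A dichotomy for the Weierstrass-type functions}, Invent. Math. 226 (2021).

\bibitem{Ru} D.~Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES 50 (1979).

\bibitem{Sh} P.~Shmerkin, \emph{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. 24 (2014).

\bibitem{Te} G.~Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, Amer. Math. Soc., 2000.

\bibitem{Ts} M.~Tsujii, \emph{Fat solenoidal attractors}, Nonlinearity 14 (2001).

\bibitem{Yo} Y.~Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
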